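\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Independence of the eigenvalues of polygons]{Flat triangles, differential Galois groups and spectra of polygons: independence of the eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the positive Dirichlet (or Neumann) eigenvalues of almost every Euclidean triangle are algebraically independent over $\Qq$. The same holds, for each $n\geq 3$, for almost every Euclidean, spherical or hyperbolic $n$-gon. In particular these spectra are non-resonant. The proof combines an Ax--Schanuel theorem for Airy and Bessel functions with a result of independent interest: when a generic triangle is flattened, every analytic branch of eigenvalues converges to the lowest threshold.
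\end{abstract}

\maketitle

\section{Introduction}

Linear relations with rational coefficients among the eigenvalues of a Laplace operator, or among their square roots, are known as resonances. Their absence governs the long-time distribution of solutions of the wave and Schr\"odinger equations, and it is a hypothesis in controllability theorems such as that of~\cite{cmsb}. It plays the role that linear independence of zeros of $L$-functions has in prime number theory~\cite{rs}. Deciding it for a given domain is usually out of reach, so one asks whether it holds for most members of a family.

For infinite-dimensional families the answer is known. Uhlenbeck~\cite{uhl} proved generic simplicity of the spectrum. Privat and Sigalotti~\cite{ps} proved that the Dirichlet eigenvalues of a generic regular domain are $\Qq$-linearly independent. F\"urst, Hekkelman and Leimbach~\cite{fhl} recently did so for a generic metric on a closed manifold, allowing rational powers of the eigenvalues. In those settings arbitrarily many independent deformations are available to destroy a given relation.

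The shape of a triangle has only two parameters, and there even simplicity is delicate. Hillairet and Judge proved it for almost every $n$-gon with $n\geq 4$ by deforming a rectangle~\cite{hj1}, and later for the Dirichlet spectrum of almost every triangle~\cite{hj2}. Rectangles are of no help against resonances, since their eigenvalues span a $\Qq$-vector space of dimension at most $2$. As far as we know, generic non-resonance of $n$-gons was open for every $n$.

\medskip

We prove it, and in fact we exclude all polynomial relations. Throughout, we fix either the Dirichlet condition, called case (D), or the Neumann condition, called case (N). We write $\lambda_1\leq\lambda_2\leq\cdots$ for the \emph{positive} eigenvalues, repeated according to multiplicity. For $0<s<1$ and $t>0$, let $T(s,t)$ be the triangle with vertices $(0,0)$, $(1,0)$, $(s,t)$. Every triangle is similar to one of these.

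\begin{theorem}\label{th-tri}
There is a countable set $\Sigma\subset(0,1)$ such that, for each $s\in(0,1)\setminus\Sigma$ and all but countably many $t>0$, the numbers
$$
s,\quad t,\quad \lambda_1(T(s,t)),\quad\lambda_2(T(s,t)),\quad\ldots
$$
are algebraically independent over $\Qq$.
\end{theorem}

By an $n$-gon we mean the region bounded by a simple closed curve made of $n$ geodesic segments; on the sphere, it must lie in an open hemisphere. Null sets are defined using the coordinates of the vertices.

\begin{theorem}\label{th-pol}
Let $n\geq 3$. For almost every $n$-gon in the Euclidean plane, the unit sphere or the hyperbolic plane, the numbers $\lambda_1,\lambda_2,\ldots$ are algebraically independent over $\Qq$.
\end{theorem}

\begin{remark}
The proof produces no explicit triangle with this property, and the exceptions are dense (Example~\ref{ex-dense}). We also make no claim about relations between the Dirichlet and the Neumann spectra.
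\end{remark}

\begin{remark}
For the polygons of Theorem~\ref{th-pol}, the frequencies $\sqrt{\lambda_j}$ are $\Qq$-linearly independent. By Kronecker's theorem, any finite superposition $\sum c_j\cos(\sqrt{\lambda_j}\,\tau+\theta_j)$ is then distributed, over long intervals of time $\tau$, like a sum of independent random variables. Its characteristic function is $u\mapsto\prod J_0(c_ju)$.
\end{remark}

We now state the two ingredients of the proof. Put
$$
a=\frac1{1-s},\qquad b=\frac1s,\qquad I=(-s,1-s),\qquad \ell(x)=\min(1-ax,1+bx),
$$
and let $T=\{(x,y)\mid x\in I,\ 0<y<\ell(x)\}$. The numbers $t^2\lambda_j(T(s,t))$ are the positive eigenvalues of the form
$$
q_t(u)=\int_T(t^2u_x^2+u_y^2)\,dx\,dy
$$
on $H^1_0(T)$ or $H^1(T)$. By the Kato--Rellich theorem~\cite[VII, Th.~3.9 and \S4]{kato}, they can be labelled as real-analytic functions $E_i(t)$ of $t>0$, with real orthonormal eigenfunctions $u_i(t)$ depending analytically on $t$. We call the $E_i$ the \emph{branches}, and we set
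$$
\Lambda_i(t)=\frac{E_i(t)-\pi^2}{t^{2/3}}\ \text{ in case (D)},\qquad
\Lambda_i(t)=\frac{E_i(t)}{t^2}\ \text{ in case (N)}.
$$
Let $\mu_1(s)<\mu_2(s)<\cdots$ be the positive eigenvalues of the one-dimensional problem
\begin{align}
-\psi''+2\pi^2\max(a\xi,-b\xi)\psi&=\mu\psi, &&\psi\in L^2(\Rr),&&\text{in case (D)},\label{eq-modD}\\
-(\ell\psi')'&=\mu\ell\psi, &&\textstyle\int_I\ell\psi'^2<\infty,&&\text{in case (N)}.\label{eq-modN}
\end{align}

\begin{theorem}\label{th-branch}
Assume that $(a/b)^{2/3}$ is not a quotient of two zeros of the Airy function $\Ai$. Then there is an injective map $i\mapsto j(i)$ such that, for every branch, $\Lambda_i(t)\to\mu_{j(i)}(s)$ as $t\to0$.
\end{theorem}

\begin{proposition}\label{pr-model}
The real-analytic functions $s,\mu_1(s),\mu_2(s),\ldots$ on $(0,1)$ are algebraically independent over $\Cc$.
\end{proposition}

For an eigenvalue of fixed rank, asymptotics of this type are well known (see~\cite{fs,ob} for case (D)). But a relation propagates along branches, and the rank of a branch could a priori tend to infinity through successive crossings. In the setting of~\cite{hj2}, Hillairet and Judge show that each branch tends to some threshold $k^2\pi^2$. This would not suffice here, since the model eigenvalues attached to different $k\geq1$ are algebraic multiples of each other. We therefore have to exclude the higher thresholds.

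To do so, we first use a virial inequality to show that a branch carries very little energy, on average over $t$, in the transverse modes below its threshold (Section~\ref{sec-virial}). We then show that the apex of the triangle forces energy into the lowest mode too often for this to be possible (Section~\ref{sec-exclusion}). The idea of reaching a contradiction by summing the effects of many avoided crossings is due to Hillairet and Judge~\cite{hj3}, who used it for hyperbolic triangles with a cusp.

Proposition~\ref{pr-model} holds because the differential Galois group of a sum of distinct pull-backs of the Airy or Bessel equation is as large as possible. It follows from a statement of Ax--Schanuel type, proved in Section~\ref{sec-criterion} by the method of Ax~\cite{ax} and of Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite{bcfn}.

\medskip

\textbf{Notation.} We use $f\ll g$ and $f=O(g)$ interchangeably, and $f\asymp g$ means $f\ll g\ll f$. In Sections~\ref{sec-virial} and~\ref{sec-exclusion}, estimates hold for all sufficiently small $t$, and the constants may depend on $s$ and on the branch.

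\section{A differential criterion for independence}\label{sec-criterion}

We consider the system $Y'=A(z)Y$, where
$$
A(z)=\begin{pmatrix}0&\beta(z)\\ \gamma(z)&0\end{pmatrix},\qquad
(\beta,\gamma)=\begin{cases}(1,z)&\text{in case (D)},\\ (1/z,-z)&\text{in case (N)}.\end{cases}
$$
It has the solution $(\Ai,\Ai')$, respectively $(J_0,zJ_0')$, and we put $R=\Ai'/\Ai$, respectively $R=zJ_0'/J_0$. We need two classical facts.

-- The differential Galois group over $\Cc(z)$ is $SL(2)$, see~\cite{kolchin,vdps}. Hence no non-zero solution $(y_1,y_2)$ has $y_2/y_1$ algebraic.

-- Let $(\alpha,\zeta)=(\frac14,\frac23z^{3/2})$ in case (D) and $(\alpha,\zeta)=(\frac12,iz)$ in case (N). The expansions at infinity of the Airy and Hankel functions~\cite[\S9.7, \S10.17]{dlmf} give a formal fundamental matrix
\begin{equation}\label{eq-formal}
S(z)\diag(e^{\zeta},e^{-\zeta}),\qquad S(z)\in\diag(z^{-\alpha},z^{\alpha})\,GL(2,\Cc[[\zeta^{-1}]]).
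\end{equation}

\begin{lemma}\label{lm-gauge}
Let $z$, $\tilde z$ be non-zero meromorphic functions on a compact connected Riemann surface $X$, with $z$ non-constant. Suppose that $M\in SL(2,\Cc(X))$ satisfies
\begin{equation}\label{eq-gauge}
dM=A(z)M\,dz-MA(\tilde z)\,d\tilde z.
\end{equation}
Then $\tilde z/z$ is constant, equal to a root of unity.
\end{lemma}

\begin{proof}
Where $z$ is finite, $A(z)dz$ has at most a simple pole, with nilpotent residue. So at a point where $z$ and $\tilde z$ are both finite, the leading term of~\eqref{eq-gauge} shows that the order of $M$ is an eigenvalue of a nilpotent operator. Thus $M$ is holomorphic there.

At a pole of $z$ we use formal Puiseux series. If $\tilde z$ were finite at that point, each row $n$ of $S(z)^{-1}M$ would satisfy $dn=\pm n\,d\zeta-nA(\tilde z)d\tilde z$. This forces $n=0$, because $d\zeta$ has a pole of order $>1$. The same argument applies to $M^{-1}$, so $z$ and $\tilde z$ have the same poles.

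At a common pole, each entry $n$ of $S(z)^{-1}MS(\tilde z)$ satisfies $dn=n\,d(\pm\zeta\pm\tilde\zeta)$ for some choice of signs. If $n\neq0$, then $dn/n$ has at most a simple pole. Hence $\pm\zeta\pm\tilde\zeta$ has no pole, and $n$ has order $0$. It follows that $z$ and $\tilde z$ have the same order, and that
$$
M=\diag(z^{-\alpha},z^{\alpha})\cdot O(1)\cdot\diag(\tilde z^{\alpha},\tilde z^{-\alpha}).
$$
Therefore $M_{11}$, $M_{22}$, $M_{12}$ are holomorphic on $X$, hence constant, and $M_{12}=0$ since it vanishes at the poles of $z$.

The $(1,1)$ entry of~\eqref{eq-gauge} now gives $M_{21}=0$. With $c=M_{22}/M_{11}$, the off-diagonal entries give
$$
\beta(\tilde z)d\tilde z=c\,\beta(z)dz,\qquad \gamma(\tilde z)d\tilde z=c^{-1}\gamma(z)dz.
$$
Their quotient shows that $\tilde z/z$ is constant. Their product shows that its cube (case (D)) or its square (case (N)) is $1$.
\end{proof}

\begin{proposition}\label{pr-as}
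Let $z_1,\ldots,z_n$ be non-constant, non-vanishing holomorphic germs at a point of $\Cc$. Assume that no quotient $z_i/z_j$, $i\neq j$, is a constant root of unity. Then the field generated by the $z_i$ and the $R(z_i)$ has transcendence degree at least $n+1$ over $\Cc$.
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the field of meromorphic germs, with its usual derivation $D$. Let $Y_i$ be the value at $z_i$ of a local fundamental matrix of determinant $1$ whose first column is the solution named above. The field $F$ generated by the $z_i$ and the entries of the $Y_i$ is obtained from the field of the statement by adjoining the $2n$ entries of the first rows. So we assume that $F$ has transcendence degree $\leq3n$, and we seek a contradiction.

In the space $\Omega$ of K\"ahler differentials of $\mathcal M/\Cc$, put
$$
\theta_i=Y_i^{-1}\bigl(dY_i-A(z_i)Y_i\,dz_i\bigr),\qquad
\theta=(\theta_i)\in\mathfrak{sl}_2^n\otimes_{\Cc}\Omega.
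$$
Direct differentiation gives $d\theta_i=-\theta_i\wedge\theta_i$. The contraction $\iota_D$ kills $\theta$ by the chain rule, and hence so does the Lie derivative $L_D=\iota_Dd+d\iota_D$.

Let $\omega_1,\ldots,\omega_m$ be a basis of the $\Cc$-span of the $3n$ components of $\theta$. These forms are independent over $\mathcal M$. Indeed, applying $L_D$ to a shortest relation with one coefficient equal to $1$ shows that all its coefficients are constant. They lie in the space $\mathcal M\,dF$, which has dimension $\leq 3n$, and in the kernel of $\iota_D$, which does not contain $dz_1$. Hence $m<3n$.

Write $\theta=\sum X_k\omega_k$, and let $\mathfrak h$ be the span of the $X_k$. We have
$$
\sum_k X_k\,d\omega_k=-\sum_{k<l}[X_k,X_l]\,\omega_k\wedge\omega_l.
$$
Reducing modulo $\mathfrak h$, we see that $\mathfrak h$ is a Lie subalgebra of $\mathfrak{sl}_2^n$, and it is proper. By Goursat's lemma for products of simple Lie algebras, either its projection to some factor is proper, or its projection to some pair of factors is the graph of an automorphism of $\mathfrak{sl}_2$.

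In the first case, the projection to the $i$-th factor, say, preserves a line $\Cc v$. Then $(y_1,y_2)=Y_iv$ is such that $\varrho=y_2/y_1$ satisfies $d\varrho=(\gamma(z_i)-\beta(z_i)\varrho^2)dz_i$ in $\Omega$. So $\varrho$ is algebraic over $\Cc(z_i)$, which is impossible.

In the second case, $\theta_i=g\theta_jg^{-1}$ for some $i\neq j$ and $g\in SL(2,\Cc)$. Then $M=Y_igY_j^{-1}$ satisfies~\eqref{eq-gauge} in $\Omega$, with $(z,\tilde z)=(z_i,z_j)$. In particular its entries are algebraic over $\Cc(z_i,z_j)$. If $z_i$ and $z_j$ are algebraically dependent, Lemma~\ref{lm-gauge} contradicts the hypothesis. If they are independent, $M$ is an algebraic function of two variables. Fixing $z_j$ at a general value gives a solution of~\eqref{eq-gauge} with $\tilde z$ constant, which the lemma also forbids.
\end{proof}

\section{The one-dimensional case: proof of Proposition~\ref{pr-model}}

The $\mu_j(s)$ are simple eigenvalues of analytic families, so they are real-analytic. Each of them stays between two positive constants for $0<s<1$. In case (D), this follows from the min-max principle, since $a,b\geq1$ and $\min(a,b)\leq2$. In case (N), the upper bound follows from min-max and $\operatorname{dist}(x,\partial I)\leq\ell(x)\leq1$. The lower bound will be seen in a moment.

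In case (D), put $z_j^+=-(2\pi^2a)^{-2/3}\mu_j$ and $z_j^-=-(2\pi^2b)^{-2/3}\mu_j$. The eigenfunction is a multiple of $\Ai(z_j^++(2\pi^2a)^{1/3}\xi)$ for $\xi>0$, and of $\Ai(z_j^--(2\pi^2b)^{1/3}\xi)$ for $\xi<0$.

In case (N), put $z_j^+=\sqrt{\mu_j}/a$ and $z_j^-=\sqrt{\mu_j}/b$. The eigenfunction is a multiple of $J_0(z_j^\pm\ell(x))$ for $\pm x>0$. It has mean zero, so it changes sign, and therefore $\sqrt{\mu_j}$ is at least the first zero of $J_0$.

In both cases, $z_j^-$ tends to $0$ as $s\to0$ while $z_j^+$ stays away from $0$, and the roles are exchanged as $s\to1$. Hence the $2N$ functions $z_j^\pm$, $j\leq N$, are non-constant, and no two of them have identically the same modulus. Proposition~\ref{pr-as} applies to their germs at any point of $(0,1)$. It shows that the $z_j^\pm$ and $R(z_j^\pm)$ generate a field of transcendence degree at least $2N+1$.

On the other hand, matching the two halves of the eigenfunction at the origin gives
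$$
a^{1/3}R(z_j^+)+b^{1/3}R(z_j^-)=0,\quad\text{respectively}\quad aR(z_j^+)+bR(z_j^-)=0.
$$
So all these generators are algebraic over the field generated by the $2N+1$ functions $s$, $\mu_j$, $R(z_j^+)$. The latter must then be algebraically independent. \qed

\section{Behavior of a branch near its threshold}\label{sec-virial}

We fix $s$ and a branch $E=E(t)$, with normalized eigenfunction $u$. For $x\in I$ and $0<z<1$, put
$$
w(x,z)=u(x,\ell(x)z),\qquad P(x,z)=tu_x(x,\ell(x)z).
$$
Let $d\sigma=\ell(x)dx$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(d\sigma)$ or $L^2(d\sigma\,dz)$, and $(\cdot,\cdot)$ refers to $L^2(dz)$. Then $\|w\|=1$, and the Hellmann--Feynman formula gives the second of the identities
\begin{equation}\label{eq-hf}
\|P\|^2+\|w_z/\ell\|^2=E,\qquad tE'=2\|P\|^2.
\end{equation}
So $E$ decreases to a limit $E_0$ as $t\to0$.

In case (D), let $H^1_*=H_0^1(0,1)$, $m_0=1$ and $e_m=\sqrt2\sin m\pi z$. In case (N), let $H^1_*=H^1(0,1)$, $m_0=0$, $e_0=1$ and $e_m=\sqrt2\cos m\pi z$ for $m\geq1$. The form domain consists of those $W$ with $W(x,\cdot)\in H^1_*$ for which $W$, $W_x$ and $W_z/\ell$ have finite norm. Put $BW=(\ell'/\ell)zW_z$, so that $\|BW\|\ll\|W_z/\ell\|$. Then $tw_x=P+tBw$, and the eigenvalue equation reads
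\begin{equation}\label{eq-weak}
\langle P,tW_x-tBW\rangle+\langle w_z/\ell,W_z/\ell\rangle=E\langle w,W\rangle
\end{equation}
for all $W$ in the form domain.

For $\phi\in H^1_*$, let $f_\phi=(w,\phi)$ and $p_\phi=(P,\phi)$. Taking $W=g(x)\phi(z)$ with $g\in C_c^\infty(I)$, we find
\begin{equation}\label{eq-system}
tf_\phi'=p_\phi+tr_\phi,\qquad tp_\phi'=\ell^{-2}(w_z,\phi')-Ef_\phi+t\tilde r_\phi.
\end{equation}
Here $r_\phi=(Bw,\phi)$ and $\tilde r_\phi=-(\ell'/\ell)(P,\phi+z\phi')$ satisfy $\|r_\phi\|+\|\ell\tilde r_\phi\|\ll\|\phi\|_{H^1}$.

For $\phi=e_m$ we write $f_m$, $p_m$, or simply $f$, $p$. In this case $\ell^{-2}(w_z,e_m')=Vf$, where $V=m^2\pi^2/\ell^2$. We will use two identities. First, let $\eta(x)$ have bounded Lipschitz norm. Taking $W=\eta fe_m$ in~\eqref{eq-weak} gives
\begin{equation}\label{eq-energy}
\int\eta\,(p^2+(V-E)f^2)\,d\sigma\ll t\bigl(\|\eta'p\|+\|\eta p\|+m\|\eta f/\ell\|\bigr)\ll t.
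\end{equation}
Second, by~\eqref{eq-system}, the function $H=p^2+(E-V)f^2$ is locally absolutely continuous, with
\begin{equation}\label{eq-H}
H'=-V'f^2+2p\tilde r+2(E-V)fr.
\end{equation}
Thus, for $\chi\in C^1_c(I)$,
\begin{equation}\label{eq-virial}
\int\chi V'f^2\,dx=\int\chi'H\,dx+2\int\chi\,\bigl(p\tilde r+(E-V)fr\bigr)\,dx.
\end{equation}

We have $E_0\geq m_0^2\pi^2$. Let $k\geq m_0$ be the largest integer with $k^2\pi^2\leq E_0$, and put $w^\sharp=\sum_{m>k}f_me_m$. We call a mode $m\geq m_0$ \emph{open} if $m^2\pi^2<E_0$, and we set
$$
K(t)=\sum_{m\text{ open}}\|p_m\|^2.
$$

\begin{lemma}\label{lm-modes}
\emph{(1)} We have $\|tw^\sharp_x\|^2+\|w_z^\sharp/\ell\|^2+\|w^\sharp\|^2\ll t\sqrt E\,\|w_z/\ell\|\ll t$.

\emph{(2)} If $m$ is open, then $\|f_m\|^2\ll\|p_m\|+\sqrt t$ and $f_m(0)^2+p_m(0)^2\ll\|f_m\|+\|p_m\|$.

\emph{(3)} We have $E_0=k^2\pi^2$, and $\|f_k\|^2=1-O(\sqrt K+\sqrt t)$.
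\end{lemma}

\begin{proof}
(1) Take $W=w^\sharp$ in~\eqref{eq-weak} and substitute $P=tw_x-tBw$. This gives
$$
\|tw_x^\sharp\|^2+\|w_z^\sharp/\ell\|^2-E\|w^\sharp\|^2\ll t\sqrt E\,\|w_z/\ell\|.
$$
It remains to note that $\|w_z^\sharp/\ell\|^2\geq(k+1)^2\pi^2\|w^\sharp\|^2$ and that $E_0<(k+1)^2\pi^2$.

(2) With $\eta=\min(V-E,1)$, the estimate~\eqref{eq-energy} yields
\begin{equation}\label{eq-away}
\int\min((V-E)^2,1)f^2\,d\sigma\ll\|p\|^2+t.
\end{equation}
This controls $f$ outside any fixed neighborhood of the points where $V=E_0$. There are no such points if $m=0$. Otherwise there are two, both non-zero, and $V'\neq0$ at each. Choose $\chi\in C^1_c(I)$ with $\chi V'\geq0$ everywhere and $\chi V'\geq1$ near those points. By~\eqref{eq-away}, the right-hand side of~\eqref{eq-virial} is $\ll\|p\|+\sqrt t$, which proves the first bound.

On a fixed interval $J$ around $0$ we have $H\asymp p^2+f^2$. The second bound then follows from $H(0)\ll\int_J(H+|H'|)dx$ and~\eqref{eq-H}.

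(3) If $E_0>k^2\pi^2$, then all modes $m\leq k$ are open, and (1) and (2) give $K\gg1$. By~\eqref{eq-hf} we get $tE'\gg1$, which is impossible since $E$ is bounded below. So $E_0=k^2\pi^2$, and the last assertion follows from (1) and (2).
\end{proof}

When $k\geq1$, the relevant model operator on $L^2(\Rr)$ is
$$
\mathcal A_k=-\frac{d^2}{d\xi^2}+2k^2\pi^2\max(a\xi,-b\xi).
$$

\begin{proposition}\label{pr-virial}
Assume that $k\geq1$. Then $t^{-2/3}(E-E_0)$ converges as $t\to0$ to an eigenvalue $\mu$ of $\mathcal A_k$, and we have
\begin{gather}
\int_0^1K(t)\,t^{-5/3}\,dt<\infty,\label{eq-integrable}\\
\|p_k\|^2+\int|x|f_k^2\,d\sigma\ll t^{2/3}.\label{eq-local}
\end{gather}
Moreover, every sequence $t\to0$ along which $K\to0$ has a subsequence along which $t^{1/3}f_k(t^{2/3}\xi)$ converges locally uniformly to a normalized eigenfunction $\psi$ for $\mu$.
\end{proposition}

\begin{proof}
We take $m=k$ and put
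$$
U=V-E_0,\qquad\delta=E-E_0\geq0,\qquad\eps=\delta+t^{2/3},
$$
so that $t\leq\eps^{3/2}$. The function $U$ is convex with $U(0)=0$. It satisfies $U\gg|x|$, $xU'\geq U$ and $x^2/\ell^2\ll|x|U$. From~\eqref{eq-energy} with $\eta=1$ we get
\begin{equation}\label{eq-one}
\|p\|^2+\int Uf^2\,d\sigma=\delta\|f\|^2+O(t)\ll\eps.
\end{equation}
Let $\mathcal N=\int x^2(p^2+Uf^2)d\sigma$. By the Cauchy--Schwarz inequality,
$$
\|xf\|^2\leq\|xf/\ell\|^2\ll\int|x|Uf^2\,d\sigma\ll(\mathcal N\eps)^{1/2}.
$$
So~\eqref{eq-energy} with $\eta=x^2$ gives $\mathcal N\ll\eps^{3/2}\mathcal N^{1/2}+\eps^{7/4}\mathcal N^{1/4}$, and hence $\mathcal N\ll\eps^{7/3}$.

We now apply~\eqref{eq-virial} with a fixed $\chi$ equal to $\int_0^x\ell$ in a neighborhood of $0$. There we have $\chi'=\ell$ and $\chi U'\geq\ell U$. The rest of $I$ contributes $O(\mathcal N)$ to the first two integrals, and the last integral is $\ll\mathcal N^{1/2}+\delta\|xf\|\ll\eps^{7/6}$. Therefore
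$$
2\int Uf^2\,d\sigma\leq\|p\|^2+\delta\|f\|^2+O(\eps^{7/6}).
$$
Together with~\eqref{eq-one}, this gives $\|p\|^2\geq\frac13\delta\|f\|^2-O(\eps^{7/6})$.

We insert this in $tE'\geq2K+2\|p\|^2$ and use Lemma~\ref{lm-modes}~(3). A term $O(\delta\sqrt K)$ is at most $K+O(\delta^2)$, so we obtain
\begin{equation}\label{eq-diffineq}
t\eps'\geq\tfrac23\eps+K-O(\eps^{7/6}).
\end{equation}
Since $\eps\to0$, we first get $t\eps'\geq\eps/2$, hence $\eps\ll t^{1/2}$. The non-negative function $g=\log(\eps/t^{2/3})$ then satisfies $tg'\geq K/\eps-Ct^{1/12}$ for some constant $C$. Thus $g+12Ct^{1/12}$ is non-decreasing and non-negative. It follows that $g$ has a finite limit at $0$ and that $K/(t\eps)$ is integrable near $0$. So $t^{-2/3}\delta$ has a finite limit $\mu$, we have $\eps\asymp t^{2/3}$, and~\eqref{eq-integrable} and~\eqref{eq-local} hold.

Finally, let $F(\xi)=t^{1/3}f(t^{2/3}\xi)$ and $G(\xi)=p(t^{2/3}\xi)$. Both are bounded in $L^2_{\rm loc}(\Rr)$, by~\eqref{eq-local} and $\|f\|\leq 1$. By~\eqref{eq-system}, we have in this space
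$$
F'=G+o(1),\qquad G'=\bigl(2k^2\pi^2\max(a\xi,-b\xi)-\mu\bigr)F+o(1).
$$
So along a subsequence $F$ converges locally uniformly to a solution of $\mathcal A_k\psi=\mu\psi$. By~\eqref{eq-local}, the region $|\xi|>\Xi$ contributes $O(1/\Xi)$ to $\|f\|^2$. Hence $\int\psi^2=\lim\|f\|^2$, which is $1$ if $K\to0$. Sequences with $K\to0$ exist by~\eqref{eq-integrable}, so $\mu$ is an eigenvalue.
\end{proof}

\section{Exclusion of the higher thresholds: proof of Theorem~\ref{th-branch}}\label{sec-exclusion}

We keep the same notation. Until the end of the proof of Proposition~\ref{pr-exclusion} we assume that $k>m_0$, so that the mode $m_0$ is open.

Since $T$ is a convex polygon, we have $u\in H^2(T)$, see~\cite[\S3.2]{grisvard}. So $w(0)=u(0,\cdot)$ and $P(0)=tu_x(0,\cdot)$ are well defined in $L^2(0,1)$. They are the Cauchy data of the eigenfunction on the altitude.

\begin{lemma}\label{lm-trace}
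We have $f_k(0)\ll t^{-1/3}$ and $w(0)=f_k(0)e_k+O(1)$ in $L^2(0,1)$. Moreover $p_\phi(0)\ll t^{-1/6}\|\phi\|_{H^1}$, uniformly for $\phi\in H^1_*$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_J$ be the $L^2$ norm on a fixed small interval $J$ around $0$. We use the inequality $|g(0)|^2\ll\|g\|_J^2+\|g\|_J\|g'\|_J$, which also holds for vector-valued $g$.

For open $m$, both $f_m(0)$ and $p_m(0)$ are bounded by Lemma~\ref{lm-modes}~(2), and $w^\sharp(0)$ is bounded by Lemma~\ref{lm-modes}~(1). By~\eqref{eq-system} and~\eqref{eq-local}, the norms $\|p_k\|_J$, $\|tf_k'\|_J$ and $\|tp_k'\|_J$ are $\ll t^{1/3}$. Hence $f_k(0)\ll t^{-1/3}$ and $p_k(0)\ll t^{-1/6}$.

Lastly, let $\phi$ be orthogonal to all $e_m$ with $m\leq k$, and of norm $1$ in $H^1$. Then $f_\phi=(w^\sharp,\phi)$ and $(w_z,\phi')=(w_z^\sharp,\phi')$. By~\eqref{eq-system} and Lemma~\ref{lm-modes}~(1), we have $\|p_\phi\|_J+\|tp_\phi'\|_J\ll\sqrt t$, so $p_\phi(0)\ll1$.
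\end{proof}

Put $\omega=(E-m_0^2\pi^2)^{1/2}$, and define
$$
\tau(t)=\frac{\omega-\pi\arccos(\pi/\sqrt E)}{t}\ \text{ in case (D)},\qquad
\tau(t)=\frac{\omega}{t}\ \text{ in case (N)}.
$$
The numerators have positive limits, and $tE'\ll1$. Hence
\begin{equation}\label{eq-tau}
\tau\asymp t^{-1},\qquad\tau'\ll t^{-2}.
\end{equation}
Let $\Phi_+=(1-s)\tau-\pi/4$ and $\Phi_-=s\tau-\pi/4$. The next lemma computes the coupling of the modes $k$ and $m_0$ created by the apex.

\begin{lemma}\label{lm-coupling}
There is a function $\Gamma(t)$, with a non-zero limit as $t\to0$, such that
$$
(a+b)\,\Gamma\cos\Phi_+\cos\Phi_-\cdot tf_k(0)=\omega f_{m_0}(0)\cos\tau+O(t^{5/6}).
$$
\end{lemma}

\begin{proof}
In the coordinates $(X,y)=(x/t,y)$ we have $\Delta u+Eu=0$. The right-hand vertex is $(L,0)$ with $L=1/(at)$, and the angle there is $\theta=\arctan(at)$. Let $(\rho,\vartheta)$ be polar coordinates at this vertex, with $\vartheta=0$ on the base. Write $e=e_{m_0}$ and $\nu=m_0\pi/\theta=m_0\pi L+O(t)$. For any constant $c$, the function
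$$
v=Z(\rho)\,e(\vartheta/\theta),\qquad Z(\rho)=cJ_\nu(\sqrt E\rho),
$$
solves the same equation as $u$. It also satisfies the boundary condition on the two sides through the vertex. Green's formula on the part $X>0$ of the triangle therefore gives
\begin{equation}\label{eq-green}
(w(0),v_X(0,\cdot))=(P(0),v(0,\cdot)).
\end{equation}

We can choose $c=c(t)$ so that
\begin{equation}\label{eq-debye}
Z_+:=Z(L)=\cos\Phi_++O(t),\qquad Z_+':=Z'(L)=-\omega\sin\Phi_++O(t).
\end{equation}
In case (N) this is the usual expansion of $J_0$. In case (D) we use Debye's formulas~\cite[\S10.19(ii)]{dlmf}: with $\Phi=\nu(\tan\beta-\beta)-\pi/4$ and $C=(\frac12\pi\nu\tan\beta)^{-1/2}$,
$$
J_\nu(\nu\sec\beta)=C(\cos\Phi+O(\nu^{-1})),\qquad
J_\nu'(\nu\sec\beta)=-C(\sin\beta\sin\Phi+O(\nu^{-1})),
$$
uniformly for $\beta$ in compact subsets of $(0,\pi/2)$. Here $\cos\beta=\pi/\sqrt E+O(t^2)$ tends to $1/k$. Moreover $\sqrt E\sin\beta=\omega+O(t^2)$ and $\Phi=\Phi_++O(t)$, which gives~\eqref{eq-debye}.

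By Bessel's equation, $Z$ and its first three derivatives are bounded on $[L,L+1]$, and $Z''=-\omega^2Z+O(t)$ there. On the altitude we have
$$
\rho=L+\tfrac12aty^2+O(t^3),\qquad\vartheta/\theta=y+O(t^2)
$$
in $C^1[0,1]$, as well as $\rho_X=-1+O(t^2)$ and $\vartheta_X/\theta=aty+O(t^3)$. It follows that $v(0,\cdot)=Z_+e+O(t)$ in $H^1_*$, and that uniformly in $y$
$$
v_X(0,\cdot)=-Z_+'e+atZ_+h+O(t^2),\qquad h(y)=\tfrac12\omega^2y^2e(y)+ye'(y).
$$
Put $\Gamma=(e_k,h)$. Then~\eqref{eq-green} and Lemma~\ref{lm-trace} give
$$
at\Gamma Z_+f_k(0)=Z_+'f_{m_0}(0)+Z_+p_{m_0}(0)+O(t^{5/6}).
$$
At the left-hand vertex the same argument applies after the reflection $X\mapsto-X$, which changes the sign of $P$. With the obvious notation, it gives
$$
bt\Gamma Z_-f_k(0)=Z_-'f_{m_0}(0)-Z_-p_{m_0}(0)+O(t^{5/6}).
$$
We multiply these relations by $Z_-$ and $Z_+$ respectively, and add them. Since
$$
Z_+'Z_-+Z_+Z_-'=-\omega\sin(\Phi_++\Phi_-)+O(t)=\omega\cos\tau+O(t),
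$$
we obtain the stated formula.

Finally, $\omega^2$ tends to $(k^2-m_0^2)\pi^2$. Integration by parts then shows that $\Gamma$ tends to $(-1)^{k+1}2k/(k^2-1)$ in case (D), and to $(-1)^k\sqrt2$ in case (N).
\end{proof}

\begin{proposition}\label{pr-exclusion}
If $k>m_0$, then $(a/b)^{2/3}$ is a quotient of two zeros of $\Ai$.
\end{proposition}

\begin{proof}
Let $\tau_n=(n+\frac12)\pi$. When $\tau=\tau_n$, we have $\cos\tau=0$, and both $|\cos\Phi_\pm|$ equal $c_n=|\cos(s\tau_n-\pi/4)|$. The addition formula gives $c_n+c_{n+1}\geq\sin\pi s$. So the set $\mathcal G$ of those $n$ with $c_n\geq\frac12\sin\pi s$ contains one of any two consecutive integers.

Fix a small $t_0>0$. For large $n\in\mathcal G$, consider the pairwise disjoint sets
$$
\mathcal T_n=\{t\in(0,t_0)\mid |\tau(t)-\tau_n|\leq n^{-2/3}\}.
$$
By continuity, $\tau(\mathcal T_n)$ is an interval of length $2n^{-2/3}$. By~\eqref{eq-tau}, we have $t\asymp1/n$ and $\tau'\ll n^2$ on $\mathcal T_n$, so this set has measure $\gg n^{-8/3}$. Consequently, summing over large $n\in\mathcal G$,
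$$
\sum_n\int_{\mathcal T_n}t^{-5/3}\,dt\gg\sum_n\frac1n=\infty.
$$
In view of~\eqref{eq-integrable}, there is a sequence $t\to0$ in the union of the $\mathcal T_n$ along which $K\to0$.

Along this sequence $f_{m_0}(0)\to0$, by Lemma~\ref{lm-modes}~(2). We also have $\cos\tau\ll t^{2/3}$ and $|\cos\Phi_\pm|\gg1$. So Lemma~\ref{lm-coupling} shows that $t^{1/3}f_k(0)\to0$. By Proposition~\ref{pr-virial}, the eigenfunction $\psi$ of $\mathcal A_k$ for $\mu$ vanishes at $0$. On each half-line $\psi$ is a non-zero multiple of the decaying Airy solution. Hence $-(2k^2\pi^2a)^{-2/3}\mu$ and $-(2k^2\pi^2b)^{-2/3}\mu$ are both zeros of $\Ai$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-branch}]
By Proposition~\ref{pr-exclusion}, every branch has $k=m_0$.

In case (D) there are then no open modes, and $\mathcal A_1$ is the operator of~\eqref{eq-modD}. By Proposition~\ref{pr-virial}, each $\Lambda_i(t)$ tends to some $\mu_j(s)$. Consider two distinct branches, and a sequence along which both rescaled functions $f_1$ converge. By Lemma~\ref{lm-modes}~(1) and~\eqref{eq-local}, the inner product of the two eigenfunctions tends to that of the two limits $\psi$. These limits are therefore orthogonal. The spectrum of $\mathcal A_1$ is simple, so the two values of $j$ differ.

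In case (N) we have $k=0$ and $w_z=w_z^\sharp$, so Lemma~\ref{lm-modes}~(1) gives $\|w_z/\ell\|\ll t\sqrt E$. By~\eqref{eq-hf}, $tE'/E=2+O(t^2)$, hence $E/t^2$ has a finite limit $\mu>0$. It follows that $u$ is bounded in $H^1(T)$ and that $u_y\to0$. Along a subsequence, $u$ converges weakly in $H^1(T)$ and strongly in $L^2(T)$ to a normalized function $\psi(x)$. Testing the eigenvalue equation against functions of $x$ alone shows that $\psi$ solves~\eqref{eq-modN}. Distinct branches have orthogonal limits, and we conclude as before.
\end{proof}

\section{Proof of Theorems~\ref{th-tri} and~\ref{th-pol}}

\begin{proof}[Proof of Theorem~\ref{th-tri}]
By Proposition~\ref{pr-model}, a non-zero polynomial in $s$ and the $\mu_j(s)$ is a non-zero analytic function on $(0,1)$, so it has countably many zeros. The field $\Qq(\pi)$ is countable. Hence there is a countable set $\Sigma$ outside of which the numbers $s,\mu_1(s),\mu_2(s),\ldots$ are algebraically independent over $\Qq(\pi)$. We add to $\Sigma$ the countably many $s$ excluded in Theorem~\ref{th-branch}, and we fix $s\notin\Sigma$.

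Let $Q\in\Qq(\pi)[S,Y,X_1,\ldots,X_N]$ be non-zero, and let $i_1,\ldots,i_N$ be distinct. We claim that the analytic function
$$
t\mapsto Q\bigl(s,t^{1/3},\Lambda_{i_1}(t),\ldots,\Lambda_{i_N}(t)\bigr)
$$
is not identically zero. We may assume that $Y$ does not divide $Q$. By Theorem~\ref{th-branch}, the limit at $0$ is then $Q(s,0,\mu_{j(i_1)}(s),\ldots,\mu_{j(i_N)}(s))$. This is non-zero because the indices $j(i_1),\ldots,j(i_N)$ are distinct.

There are countably many such functions. So for $t$ outside a countable set, the numbers $s$, $t^{1/3}$ and $\Lambda_i(t)$ are algebraically independent over $\Qq(\pi)$. The eigenvalues of $T(s,t)$ are the numbers $\pi^2t^{-2}+t^{-4/3}\Lambda_i(t)$ in case (D) and $\Lambda_i(t)$ in case (N), so the theorem follows.
\end{proof}

To pass to polygons we use the continuation argument of~\cite{hj1}. Consider a family of eigenvalue problems indexed by an open set $\mathcal U\subset\Rr^d$, with continuous eigenvalues. We call it \emph{analytic} if each point is the center of a ball with the following property: along every segment in the ball, the positive eigenvalues can be labelled as real-analytic functions.

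\begin{lemma}\label{lm-propagate}
Consider an analytic family with $\mathcal U$ connected, and a countable set $\mathcal Q$ of polynomials $Q(\mathbf p,X_1,\ldots,X_N)$. Call $\mathbf p\in\mathcal U$ good if $Q(\mathbf p,\lambda_{n_1}(\mathbf p),\ldots,\lambda_{n_N}(\mathbf p))\neq0$ for all $Q\in\mathcal Q$ and all distinct $n_1,\ldots,n_N$. If one point is good, then almost all points are.
\end{lemma}

\begin{proof}
The good points form a Borel set. Suppose that one of the balls in the definition contains a good point. Along any segment of the ball issuing from that point, the bad points are the zeros of countably many non-zero analytic functions. Using polar coordinates, we see that almost every point of the ball is good. So the set of points near which almost every point is good is non-empty, open and closed in $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-pol}]
Let $\mathcal P_n\subset\Rr^{2n}$ be the open set of vertex lists of plane $n$-gons, angles equal to $\pi$ being allowed. For $\kappa\in\Rr$, the metric given in polar coordinates by
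$$
g_\kappa=\frac{d\rho^2}{(1+\kappa\rho^2)^2}+\frac{\rho^2d\vartheta^2}{1+\kappa\rho^2}
$$
has curvature $\kappa$, and its geodesics are straight lines. Let $\mathcal U$ be the set of pairs $(\Pi,\kappa)\in\mathcal P_n\times\Rr$ such that $1+\kappa\rho^2>0$ on the closed polygon $\Pi$. Locally, piecewise affine maps pull these problems back to a fixed polygon, and the resulting forms depend analytically on $(\Pi,\kappa)$. So the families indexed by $\mathcal P_n$ and $\mathcal U$ are analytic; see~\cite[\S\S2, 4]{hj1} and~\cite[VII, \S6]{kato}.

Every $n$-gon can be deformed within $\mathcal P_n$ to a triangle with $n-3$ extra vertices on its sides~\cite[\S3]{hj1}. By a path of affine maps, it can then be deformed to a triangle given by Theorem~\ref{th-tri}. We apply Lemma~\ref{lm-propagate} to each component of $\mathcal P_n$, with $\mathcal Q$ the set of all non-zero rational polynomials in the $X_j$. This proves the Euclidean case.

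Next, apply the lemma to each component of $\mathcal U$, with $\mathcal Q$ the set of rational polynomials $Q(\kappa,X)$ such that $Q(0,X)\neq0$. The same triangle, with $\kappa=0$, is a good point. So almost every pair $(\Pi,\kappa)$ is good.

For $\pm\kappa>0$, let $\Pi'$ be the polygon $|\kappa|^{1/2}\Pi$ with the metric $g_{\pm1}$. The eigenvalues of $(\Pi,\kappa)$ are $\pm\kappa$ times those of $\Pi'$. If the latter satisfy a non-zero rational polynomial $Q$ of degree $d$, the former satisfy $(\pm\kappa)^dQ(\pm X/\kappa)$. This polynomial belongs to $\mathcal Q$, since its value at $\kappa=0$ is the top-degree part of $Q$. So $(\Pi,\kappa)$ is not good. Fubini's theorem in the coordinates $(\Pi',\kappa)$ shows that such polygons $\Pi'$ form a null set. This proves the spherical and hyperbolic cases.
\end{proof}

\section{Examples of relations among eigenvalues}

We end with two examples, both in case (D), which indicate the limits of the results.

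\begin{example}\label{ex-dense}
Resonant triangles are dense. Indeed, suppose that $\lambda_2/\lambda_1$ is equal to a constant $c$ on an open set of pairs $(s,t)$. For some $s\notin\Sigma$, two distinct branches then satisfy $E_i=cE_{i'}$ for uncountably many $t$, hence for all $t$. Both tend to $\pi^2$, so $c=1$, and this contradicts the injectivity in Theorem~\ref{th-branch}. By continuity, $\lambda_2/\lambda_1$ therefore takes rational values on every open set.
\end{example}

\begin{example}
The conclusion of Theorem~\ref{th-branch} is not a general feature of thin domains. For the circular sector of radius $1$ and angle $t$, the variables separate. The branches are $t^2j_{k\pi/t,n}^2$, where $j_{\nu,n}$ is the $n$-th positive zero of $J_\nu$. They tend to $k^2\pi^2$, so every threshold occurs.

For triangles, the coupling in Lemma~\ref{lm-coupling} disappears to first order when $\psi(0)=0$. This happens for the odd eigenfunctions of the isosceles triangles $T(\frac12,t)$, that is, for right triangles. Our argument does not decide whether a generic right triangle is non-resonant.
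\end{example}

\begin{thebibliography}{99}

\bibitem{ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem{bcfn} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{cmsb} T. Chambrion, P. Mason, M. Sigalotti and U. Boscain, \emph{Controllability of the discrete-spectrum Schr\"odinger equation driven by an external field}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 329--349.

\bibitem{fs} L. Friedlander and M. Solomyak, \emph{On the spectrum of the Dirichlet Laplacian in a narrow strip}, Israel J. Math. 170 (2009), 337--354.

\bibitem{fhl} O. F\"urst, E.-M. Hekkelman and M. Leimbach, \emph{Generic properties of the Laplace spectrum and eigenfunctions}, arXiv:2610.40859.

\bibitem{grisvard} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

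\bibitem{hj1} L. Hillairet and C. Judge, \emph{Generic spectral simplicity of polygons}, Proc. Amer. Math. Soc. 137 (2009), 2139--2145.

\bibitem{hj2} L. Hillairet and C. Judge, \emph{Spectral simplicity and asymptotic separation of variables}, Comm. Math. Phys. 302 (2011), 291--344; erratum, ibid. 311 (2012).

\bibitem{hj3} L. Hillairet and C. Judge, \emph{Hyperbolic triangles without embedded eigenvalues}, Ann. of Math. 187 (2018), 301--377.

\bibitem{kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{kolchin} E. R. Kolchin, \emph{Algebraic groups and algebraic dependence}, Amer. J. Math. 90 (1968), 1151--1164.

\bibitem{dlmf} F. W. J. Olver et al. (eds.), \emph{NIST handbook of mathematical functions}, Cambridge Univ. Press, 2010.

\bibitem{ob} T. Ourmi\`eres-Bonafos, \emph{Dirichlet eigenvalues of asymptotically flat triangles}, Asymptot. Anal. 92 (2015), 279--312.

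\bibitem{ps} Y. Privat and M. Sigalotti, \emph{The squares of the Laplacian-Dirichlet eigenfunctions are generically linearly independent}, ESAIM Control Optim. Calc. Var. 16 (2010), 794--805.

\bibitem{vdps} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem{rs} M. Rubinstein and P. Sarnak, \emph{Chebyshev's bias}, Experiment. Math. 3 (1994), 173--197.

\bibitem{uhl} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976), 1059--1078.

\end{thebibliography}

\end{document}
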